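# Polynomially Better Approximation Factors for Max 2-CSP and Label Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** An instance of Max 2-CSP has $n$ variables, $k$ labels per variable, and constraints on pairs of variables. Put $N=nk$. The best worst-case approximation factor known is $O(N^{1/3})$, due to Charikar, Hajiaghayi, and Karloff. For satisfiable instances of Label Cover it is about $N^{0.233}$, due to Chlamtáč, Manurangsi, Moshkovitz, and Vijayaraghavan. We improve both by polynomial factors. In time $N^{O(1/\varepsilon)}$ we obtain factor $N^{2/7+\varepsilon}$ for every Max 2-CSP instance, and factor $N^{9/46+\varepsilon}$, where $9/46<0.196$, for every satisfiable Label Cover instance.

Our algorithms test a polynomial-size list of proxies built by partial contractions, as in the recent $2\to q$ norm algorithm of Hopkins and Tiegel. An entropy argument shows that some proxy is good, with no expansion assumption on the constraint graph. We do not reach the conjectured optimal exponents $1/4$ and $3-2\sqrt2$.

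## 1 Introduction

We study worst-case approximation algorithms for constraint satisfaction over large alphabets. An instance of *Max 2-CSP* is a simple graph on $n$ variables, together with a set of allowed label pairs $R_{xy}\subseteq[k]\times[k]$ for each edge $xy$. The goal is an assignment $\sigma$ of labels that maximizes the number of edges with $(\sigma(x),\sigma(y))\in R_{xy}$.

*Label Cover* is the special case in which the graph is bipartite and each constraint is a projection. That is, an edge from a left variable $x$ to a right variable $y$ requires $\sigma(y)=\pi_{xy}(\sigma(x))$. Approximation factors for both problems are measured in terms of $N=nk$.

**PCPs and two-prover games.** Satisfiable Label Cover is the starting point of many optimal inapproximability results. The PCP theorem and parallel repetition [ALM+98, Raz98] rule out a $2^{\log^{1-\varepsilon}N}$-approximation unless NP has quasi-polynomial time algorithms. The Projection Games Conjecture [Mos15] predicts hardness within $N^{c}$ for some $c>0$. Every algorithm limits how large this $c$ can be, and hence how strong the reductions built on it can be.

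**Best exponent in polynomial time?** For Max 2-CSP, the $O(N^{1/3})$-approximation of [CHK11] has, to our knowledge, not been improved since its appearance in 2009. For satisfiable Label Cover, the record is about $N^{0.233}$ [CMMV17].

Much better factors are known when the constraint graph is random. For such instances, [CMMV17] obtain exponents $1/4+\varepsilon$ and $3-2\sqrt2+\varepsilon$, respectively, and suggest that these *log-density thresholds* are optimal. This leads to our question.

> *Can the exponents $1/3$ and $0.233$ be beaten on arbitrary constraint graphs?*

**Our contribution.** We show that both can.

**Theorem 1.1** (see Theorem 3.2 for the full version). *For every $\varepsilon>0$, Max 2-CSP has a deterministic $O_\varepsilon(N^{2/7+\varepsilon})$-approximation running in time $N^{O(1/\varepsilon)}$.*

**Theorem 1.2** (see Theorem 3.5 for the full version). *For every $\varepsilon>0$, there is a randomized $N^{O(1/\varepsilon)}$-time algorithm that, on any satisfiable Label Cover instance, satisfies an expected $\Omega(N^{-9/46-\varepsilon})$ fraction of the edges.*

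Theorem 1.1 does not assume satisfiability, so it also covers Label Cover instances of any value. The table lists the exponents, omitting $\varepsilon$.

| Problem | Previous best | This work | Log-density threshold |
|---|---|---|---|
| Max 2-CSP | $1/3$ [CHK11] | $2/7\approx0.286$ | $1/4$ |
| Satisfiable Label Cover | $\approx0.233$ [CMMV17] | $9/46\approx0.196$ | $3-2\sqrt2\approx0.172$ |

**Previous polynomial-time algorithms.** Peleg [Pel07] obtained exponent $1/2$ for Label Cover. Charikar, Hajiaghayi, and Karloff [CHK11] obtained $1/3$ for general constraints. For satisfiable Label Cover, Manurangsi and Moshkovitz [MM17] reached $1/4$, which [CMMV17] then improved.

**Limitations.** We close a little more than half of each gap in the table. We do not determine the optimal exponents, and we prove no new lower bounds.

### 1.1 Corollaries for Games and PCPs

Both corollaries are proved in Appendix A.

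**Corollary 1.3.** *For every $\varepsilon>0$, the classical value of a two-prover one-round game with $n$ questions and $k$ answers can be approximated within $O_\varepsilon((nk)^{2/7+\varepsilon})$ in polynomial time.*

**Corollary 1.4.** *Unless $\mathrm{NP}=\mathrm{RP}$, for no $\varepsilon>0$ is it NP-hard to distinguish satisfiable Label Cover instances from instances of value at most $N^{-9/46-\varepsilon}$.*

### 1.2 Related Works

**Proxy lists.** We present our algorithms as proxy lists, following Hopkins and Tiegel [HT26], who build on Guth, Maldague, and Urschel [GMU23]. To approximate the $2\to4$ norm, they form a short list of directions from the rows of the input and from partial contractions of its moment tensor. Each direction is tested on the true objective. A poor test result bounds the contraction built from that direction, and this bound controls the next contraction. Our analysis has a similar feedback between tests and contractions, repeated for $O(1/\varepsilon)$ rounds.

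**Other related works.** Our two ways of producing new proxies are versions of the hair and backbone steps for Densest $k$-Subgraph [BCC+10], which [CMMV17] adapted to Label Cover. Measuring the progress of conditioning by entropy is familiar from correlation rounding [BRS11]. Our Label Cover rounding uses correlated sampling [KT02, Hol09], in the form analyzed in [LA21]. The new ingredient is the analysis of these steps on arbitrary graphs, through the trade-off in Lemma 3.1.

## 2 Technical Overview

This section is informal. It concentrates on Max 2-CSP and ignores additive terms of order $\log\log N$. Complete proofs are in Section 3.

### 2.1 Notation and Set-Up

Logarithms are in base 2. We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. If $Z-X-Y$ is a Markov chain, the chain rule gives
$$I(Z;Y)=I(Z;X)-I(Z;X\mid Y),\qquad I(Z,Y;X)=I(X;Y)+I(Z;X\mid Y). \tag{2.1}$$

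The *label-extended graph* has vertex set $\hat V=\{(v,\alpha):v\text{ a variable},\ \alpha\in[k]\}$, of size $N$, and one edge for each allowed pair. Its neighborhoods are denoted $\Gamma(\cdot)$.

For an integer $m\ge1$, let $\lfloor m\rfloor_2$ be the largest power of two not exceeding $m$. On $[1,N]$ this takes $\Lambda=\lfloor\log N\rfloor+1$ values.

### 2.2 Approximation Algorithms for Max 2-CSP

**A list of proxies.** A proxy is a set $U\subseteq\hat V$, thought of as a guess for part of the solution. Contracting the adjacency matrix with the indicator of $U$ gives the counts $|\Gamma(\hat y)\cap U|$. We use this contraction in three ways.

- *Test:* round $U$, together with a level set of the counts, to a partial assignment.
- *Pin:* form the new proxy $U\cap\Gamma(\hat y)$.
- *Step:* take a level set of the counts as a new proxy.

**Measuring a proxy.** Suppose that an optimal assignment $\sigma$ satisfies a $2^\lambda$-regular subgraph. Let $(X,Y)$ be a random edge of this subgraph, and write $\hat X=(X,\sigma(X))$. Put $s=I(X;Y)$ and $\kappa=\log N-H(X)$, so that
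$$\log N=s+\lambda+\kappa .$$

To a random proxy $U\ni\hat X$ we associate two numbers. The first is $J=I(U;X)$, the information it uses about the variable. The second is $\Delta$, the number of bits of uncertainty it removes about the label.

Suppose that every test loses a factor of at least $2^L$. Testing singletons gives $\lambda\ge L$. For a general proxy, let $c=I(U;X\mid Y)$, and let $\delta$ measure the size of the count at $\hat Y$, suitably normalized. We show that
$$\text{Test: }\ \delta\le c,\qquad \text{Pin: }\ (J,\Delta)\mapsto(s+c,\ \Delta+L-\delta),\qquad \text{Step: }\ (J,\Delta)\mapsto(J-c,\ \delta).$$
A small count makes the pinned set small. A large count is shared by few vertices, so it makes the level set small. The test limits how large the count can be.

**Baseline bound.** Let $V(\rho)$ be the largest value of $\Delta-\rho J$ over all proxies, so $0\le V(\rho)\le\kappa$. Pin and Test alone give $V(\rho)\ge V(\rho+1)+L-\rho s$. Taking $\rho=0$ and $\rho=1$ yields $\kappa\ge2L-s$. Hence $\log N\ge3L$, which is the known exponent $1/3$.

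**Using both operations.** On an arbitrary graph we have no control over $c$ and $\delta$. We therefore add the three relations with weights for which both unknowns cancel. Three inequalities of this kind give $\kappa\ge\frac52L-s$, and so $\log N\ge\frac72L$.

**What projections add.** In satisfiable Label Cover, a label passes from a left variable to a right variable with no loss. We can then work with paths of length two and test on the cheaper of their two edges. This halves the information cost, and the same argument gives $\log N\ge\frac{46}{9}L$.

### 2.3 Open Questions

**Reaching the thresholds.** Suppose all points $(J,\Delta)$ lay below the line through $(0,0)$ and $(H(X),\kappa)$. Then one Pin would give $\kappa\ge L+L^2/s$, and hence the threshold bound $\log N\ge4L$. Our loss comes from points above this line. Can they be exploited with no loss?

**Minimization.** Does the method also improve the $\tilde O(N^{1/3})$-approximation of [CHK11] for Min-Rep?

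## 3 Approximating Max 2-CSP and Label Cover

Both theorems rest on the following statement about sets of points in the plane.

**Lemma 3.1.** *Let $\kappa,\eta\ge0$, let $s,L\in\mathbb R$, and let $M\ge1$ be an integer. Let $\mathcal S_0\subseteq\dots\subseteq\mathcal S_M$ be subsets of $[0,\infty)\times(-\infty,\kappa]$ with $(0,0)\in\mathcal S_0$. Suppose that for every $d<M$ and $(J,\Delta)\in\mathcal S_d$ there are reals $c,\delta$ and points $(J_1,\Delta_1),(J_2,\Delta_2)\in\mathcal S_{d+1}$ such that*
$$\delta\le c+\eta, \tag{Test}$$
$$J_1\le s+c+\eta,\qquad \Delta_1\ge\Delta+L-\delta-\eta, \tag{Pin}$$
$$J_2\le J-c+\eta,\qquad \Delta_2\ge\delta-\eta. \tag{Step}$$
*Then, with absolute implied constants,*
$$\kappa+s\ge\tfrac52L-O(\eta+\kappa/M)\qquad\text{and}\qquad\kappa+2s\ge\tfrac{28}{9}L-O(\eta+\kappa/M).$$

*Proof.* For $\rho\ge0$, let $V_d(\rho)=\sup\{\Delta-\rho J:(J,\Delta)\in\mathcal S_d\}$. This lies in $[0,\kappa]$, is nondecreasing in $d$, and is nonincreasing in $\rho$.

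**Choosing the depth.** Let $\mathcal R=\{0,\frac12,\frac23,1,\frac{10}9,2,3,18\}$. The sum $\sum_{\rho\in\mathcal R}V_d(\rho)$ grows by at most $8\kappa$ in total. So there is $d<M$ with $V_{d+1}(\rho)\le V_d(\rho)+8\kappa/M$ for all $\rho\in\mathcal R$. Fix this $d$ and write $V=V_d$. We write $\succeq$ for an inequality that holds up to an additive $O(\eta+\kappa/M)$.

**Eliminating $c$ and $\delta$.** Let $\rho\in[0,2]$, $t\in[0,1]$, and $\rho'=\rho+1-t$. For every $(J,\Delta)\in\mathcal S_d$, conditions (Pin) and (Step) give
$$V_{d+1}(\rho)\ \ge\ \Delta_1-\rho J_1\ \succeq\ \Delta+L-\delta-\rho(s+c),$$
$$t\,V_{d+1}(\rho'/t)\ \ge\ t\Delta_2-\rho'J_2\ \succeq\ t\delta-\rho'(J-c).$$
When $t=0$ we read the left side of the second line as $0$; the line remains valid because $J_2\ge0$.

The right sides add up to
$$\Delta-\rho'J+L-\rho s+(1-t)(c-\delta).$$
By (Test), the last term is at least $-\eta$. Taking the supremum over $\mathcal S_d$, we obtain
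$$V(\rho)+t\,V(\rho'/t)\ \succeq\ V(\rho')+L-\rho s,$$
provided that the arguments of $V$ lie in $\mathcal R$.

**The first bound.** The choices $(\rho,t)=(0,\frac12),(\frac12,\frac12),(1,0)$ give
$$\begin{aligned}
V(0)+\tfrac12V(1)&\succeq V(\tfrac12)+L,\\
V(\tfrac12)+\tfrac12V(2)&\succeq V(1)+L-\tfrac12s,\\
V(1)&\succeq V(2)+L-s.
\end{aligned}$$
Adding these with weights $1,1,\frac12$ leaves $V(0)\succeq\frac52L-s$.

**The second bound.** The choices $(\rho,t)=(0,\frac13),(\frac23,\frac59),(\frac{10}9,\frac19),(2,0)$ give
$$\begin{aligned}
V(0)+\tfrac13V(2)&\succeq V(\tfrac23)+L,\\
V(\tfrac23)+\tfrac59V(2)&\succeq V(\tfrac{10}9)+L-\tfrac23s,\\
V(\tfrac{10}9)+\tfrac19V(18)&\succeq V(2)+L-\tfrac{10}9s,\\
V(2)&\succeq V(3)+L-2s.
\end{aligned}$$
Adding these with weights $1,1,1,\frac19$ and using $V(18)\le V(3)$ leaves $V(0)\succeq\frac{28}9L-2s$. Both claims follow from $V(0)\le\kappa$. $\square$

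### 3.1 Max 2-CSP

**Theorem 3.2** (full version of Theorem 1.1). *For every integer $M\ge1$, there is a deterministic $N^{O(M)}$-time algorithm that approximates Max 2-CSP within $N^{2/7+O(1/M)}\Lambda^{O(1)}$.*

We may assume that the constraint graph is bipartite. Indeed, number the variables in binary and split them according to one bit. One of these $\lceil\log n\rceil$ bipartitions keeps a $1/\lceil\log n\rceil$ fraction of the edges satisfied by an optimal assignment, and we try them all.

Give all left variables one positive weight and all right variables another, and write $w(v)$ for the weight of $v$. The *efficiency* of an assignment to a set $S$ of variables is the number of edges inside $S$ that it satisfies, divided by $\sum_{v\in S}w(v)$. The main work is to find one efficient partial assignment.

**Lemma 3.3.** *Suppose that an assignment $\sigma$ satisfies a nonempty set $P$ of edges, and that every variable $v$ incident to $P$ has*
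$$\frac{w(v)}{16\Lambda^2}\le\deg_P(v)\le w(v). \tag{3.1}$$
*Given only the instance and the weights, we can find a partial assignment of efficiency at least $\xi=N^{-2/7-O(1/M)}\Lambda^{-O(1)}$ in time $N^{O(M)}$.*

*Proof of Theorem 3.2.* Let $P_0$ be the set of edges satisfied by an optimal assignment, and put $\mathrm{OPT}=|P_0|$. Group the edges of $P_0$ by the values of $\lfloor\deg_{P_0}(\cdot)\rfloor_2$ at their left and right ends. Some group $P_1$ has $m\ge\mathrm{OPT}/\Lambda^2$ edges.

Take twice these two values as the left and right weights; the algorithm tries all $\Lambda^2$ possibilities. Every variable $v$ incident to $P_1$ then has $w(v)/2\le\deg_{P_0}(v)\le w(v)$. These variables therefore have total weight at most $4\,\mathrm{OPT}\le4\Lambda^2m$.

The algorithm repeats the following round until no satisfiable edge remains. It runs the procedure of Lemma 3.3 and drops isolated variables from the output, which cannot lower the efficiency. It then fixes the labels found and deletes all edges that touch a fixed variable.

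Consider a round at whose start the fixed variables have total weight at most $m/2$. At least $m/2$ edges of $P_1$ remain. In this subgraph, repeatedly remove any variable of degree below $w(v)/(16\Lambda^2)$. This removes at most $m/4$ edges and leaves a nonempty set $P$ satisfying (3.1). Hence the round has efficiency at least $\xi$.

Together, these rounds fix variables of total weight more than $m/2$. So they satisfy at least $\xi m/2\ge\xi\,\mathrm{OPT}/(2\Lambda^2)$ edges. $\square$

It remains to prove Lemma 3.3.

**Constructing the list.** For $U\subseteq\hat V$, the *list size* of a variable is the number of its labels in $U$. Partition $U$ into at most $2\Lambda$ *classes*, according to the side of the variable and the value $\lfloor\text{list size}\rfloor_2$. Split each class into at most $\Lambda$ *parts*, according to $\lfloor|\Gamma(\hat x)|\rfloor_2$, discarding isolated vertices.

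For a set $C\subseteq\hat V$ and a power of two $\tau\le N$, define
$$W(C,\tau)=\{\hat y\in\hat V:\ \tau\le|\Gamma(\hat y)\cap C|<2\tau\}.$$

Let $\mathcal L_0$ consist of $\hat V$ and all singletons. To obtain $\mathcal L_{d+1}$, add to $\mathcal L_d$ all sets $C\cap\Gamma(\hat y)$ and $W(C,\tau)$, where $C$ is a part of a set in $\mathcal L_d$. Then $\mathcal L_M$ has $N^{O(M)}$ members and can be computed in that time.

**Testing the list.** For each $U\in\mathcal L_M$, each class $C$ of $U$, and each $\tau$ with $W(C,\tau)\ne\emptyset$, form a partial assignment as follows.

1. Every variable that has a label in $W(C,\tau)$ takes one such label.
2. Every variable of $C$ takes its label in $C$ that is adjacent to the most labels chosen in step 1.

The procedure returns the most efficient of these assignments. Let $2^{-L}$ be its efficiency.

**Random proxies.** Let $(X,Y)$ be a uniformly random edge of $P$, oriented at random. Thus $X$ and $Y$ have the same law. Write $\hat X=(X,\sigma(X))$ and $\hat Y=(Y,\sigma(Y))$, and set
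$$\lambda=H(X\mid Y),\qquad s=I(X;Y),\qquad\kappa=\log N-H(X).$$

A *proxy of depth $d$* is a random set $U\in\mathcal L_d$, jointly distributed with $X$, such that $\hat X\in U$ always. We take $U-X-Y$ to be a Markov chain. Define
$$g(U)=\mathbb E\log|U|-H(X\mid U).$$
This is nonnegative, because $X$ takes at most $|U|$ values given $U$. The next lemma says that poor test results bound the contraction.

**Lemma 3.4.** *Let $U$ be a proxy of depth at most $M$. Let $C$ be the class of $U$ containing $\hat X$, and let $T=|\Gamma(\hat Y)\cap C|$. Then*
$$\mathbb E\log T\le\lambda-L+g(U)+O(\log\Lambda).$$

*Proof.* Since $\hat X\in\Gamma(\hat Y)$, we have $T\ge1$. Put $\tau=\lfloor T\rfloor_2$. Suppose that $C$ involves $a$ variables, with list sizes in $[\ell,2\ell)$, and that $W(C,\tau)$ involves $b$ variables.

In the test for $(U,C,\tau)$, the labels chosen in step 1 have at least $b\tau$ edges to $C$. Step 2 keeps at least a $1/(2\ell)$ fraction of them. Since $a\ell\le|U|$ and $T\le2\tau$,
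$$2^{-L}\ge\frac{abT}{4|U|\,\big(a\,w(X)+b\,w(Y)\big)}.$$
Equivalently,
$$T\le2^{2-L}\,|U|\,w(Y)\,\Theta,\qquad\text{where}\quad\Theta=\frac1a+\frac{w(X)}{b\,w(Y)}. \tag{3.2}$$

Condition on $U$, and let $\mu$ be the conditional law of $X$. Given $X=x$, the variable $Y$ is a uniform $P$-neighbor of $x$. Hence
$$\mathbb E\Big[\frac{\Theta}{\mu(X)}\ \Big|\ U\Big]=\sum_{x:\,\mu(x)>0}\frac1a\ +\sum_{x:\,\mu(x)>0}\ \sum_{y:\,xy\in P}\frac{w(x)}{\deg_P(x)}\cdot\frac1{b\,w(y)},$$
where $a$ and $b$ are evaluated at $(X,Y)=(x,y)$.

Each class contributes at most $1$ to the first sum. In the second sum, group the terms by the pair $(C,\tau)$. Within one group, $y$ takes at most $b$ values, and each $y$ occurs with at most $\deg_P(y)\le w(y)$ values of $x$. By (3.1), the group contributes at most $16\Lambda^2$. There are at most $2\Lambda^2$ groups, so the expectation is $O(\Lambda^4)$.

Jensen's inequality now gives $\mathbb E\log\Theta\le-H(X\mid U)+O(\log\Lambda)$. Also $\lambda=\mathbb E\log\deg_P(Y)$, so (3.1) gives $\mathbb E\log w(Y)\le\lambda+O(\log\Lambda)$. Taking logarithms and expectations in (3.2) finishes the proof. $\square$

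*Proof of Lemma 3.3.* We first apply Lemma 3.4 to two special proxies. For $U=\{\hat X\}$ we have $T=1$ and $g(U)=0$. For $U=\hat V$ we have $T=|\Gamma(\hat Y)|$ and $g(U)=\kappa$. Since $\hat X$ and $\hat Y$ have the same law, we obtain
$$\lambda\ge L-O(\log\Lambda),\qquad\mathbb E\log|\Gamma(\hat X)|\le\lambda-L+\kappa+O(\log\Lambda). \tag{3.3}$$

To a proxy $U$ we associate the point
$$J=I(U;X),\qquad\Delta=\kappa-g(U)=\log N-\mathbb E\log|U|-J.$$
Let $\mathcal S_d$ be the set of points of proxies of depth $d$. The proxy $\hat V$ gives $(0,0)\in\mathcal S_0$. We check the hypotheses of Lemma 3.1 with $\eta=O(\log\Lambda)$.

Fix a proxy $U$ of depth $d<M$. Let $C'$ be the part of $U$ containing $\hat X$, and let $T'=|\Gamma(\hat Y)\cap C'|$. Set
$$c=I(U;X\mid Y),\qquad\delta=\mathbb E\log T'+L-\lambda-g(U)+c.$$

**Test.** Since $1\le T'\le T$, Lemma 3.4 gives $\delta\le c+O(\log\Lambda)$.

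**Pin.** The set $U_1=C'\cap\Gamma(\hat Y)$ lies in $\mathcal L_{d+1}$, contains $\hat X$, and has size $T'$. So the joint law of $(U_1,X)$ defines a proxy of depth $d+1$.

The set $U_1$ is determined by $U$, $Y$, and the index of the part, which has $O(\log\Lambda)$ bits. By (2.1), $J_1\le s+c+O(\log\Lambda)$. Using $\log N=s+\lambda+\kappa$,
$$\Delta_1\ge\log N-\mathbb E\log T'-s-c-O(\log\Lambda)=\Delta+L-\delta-O(\log\Lambda).$$

**Step.** The set $U_2=W(C',\lfloor T'\rfloor_2)$ lies in $\mathcal L_{d+1}$ and contains $\hat Y$. So the joint law of $(U_2,Y)$ defines a proxy of depth $d+1$.

The set $U_2$ is determined by $U$ and $O(\log\Lambda)$ further bits. By (2.1), $J_2\le J-c+O(\log\Lambda)$.

Every vertex of $U_2$ has at least $T'/2$ neighbors in $C'$, and every vertex of $C'$ has degree at most $2|\Gamma(\hat X)|$. Counting the edges between the two sets gives $|U_2|\,T'\le4|U|\,|\Gamma(\hat X)|$. Therefore
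$$\begin{aligned}
\Delta_2&\ge\Delta+\mathbb E\log T'-\mathbb E\log|\Gamma(\hat X)|+c-O(\log\Lambda)\\
&=\delta+\big(\lambda-L+\kappa-\mathbb E\log|\Gamma(\hat X)|\big)-O(\log\Lambda).
\end{aligned}$$
By (3.3), this is at least $\delta-O(\log\Lambda)$.

**Conclusion.** The first bound of Lemma 3.1, together with (3.3) and $\kappa\le\log N$, gives
$$\log N=\lambda+(\kappa+s)\ge\tfrac72L-O\Big(\log\Lambda+\frac{\log N}M\Big).$$
Hence $2^{-L}\ge N^{-2/7-O(1/M)}\Lambda^{-O(1)}$. $\square$

### 3.2 Label Cover

**Theorem 3.5** (full version of Theorem 1.2). *For every integer $M\ge1$, there is a randomized $N^{O(M)}$-time algorithm that, on any satisfiable Label Cover instance, satisfies an expected $\Omega(N^{-9/46-O(1/M)})$ fraction of the edges.*

Here every edge is satisfied by the optimum, so the algorithm knows the edge distribution used in the analysis. This lets us use probability tables as proxies. We need one standard fact, which we prove at the end of the section.

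**Fact 3.6** (correlated sampling). *Let $(E_z)$ be independent exponential random variables of mean 1, indexed by a finite set. For a distribution $\mu$ on this set, let $z(\mu)$ minimize $E_z/\mu(z)$. Then, whenever $\mu(z),\nu(z)>0$,*
$$\Pr[z(\mu)=z(\nu)=z]\ge\frac{\mu(z)\nu(z)}{\mu(z)+\nu(z)}.$$

*Proof of Theorem 3.5.* Fix a satisfying assignment $\sigma$, and discard isolated variables. Let $(X,Y)$ be a uniformly random edge, with $X$ on the left. Let $X'$ be a fresh uniform neighbor of $Y$. Then $(X',Y)$ is also a uniformly random edge.

**Proxies.** A proxy consists of two objects.

- A random tuple $Z$ of left variables, specified by its law given $X$. We take $Z-X-Y-X'$ to be a Markov chain.
- A table of label guesses $p(\alpha\mid x,z,\zeta)\ge0$ with $\sum_\alpha p(\alpha\mid x,z,\zeta)\le1$, where $\zeta$ ranges over all labelings of the tuple $z$.

The algorithm stores the table for every $\zeta$. The analysis always takes $\zeta=\sigma(z)$, and we usually omit $\zeta$ from the notation.

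Contracting the table with the constraints gives guesses for the right labels:
$$\bar p(\beta\mid x,y,z)=\sum_{\alpha\in\pi_{xy}^{-1}(\beta)}p(\alpha\mid x,z),\qquad q(\beta\mid y,z)=\mathbb E\big[\bar p(\beta\mid X,y,z)\ \big|\ Y=y,Z=z\big].$$
Define
$$g=\mathbb E\log\frac1{p(\sigma(X)\mid X,Z)},\qquad\gamma=\mathbb E\log\frac1{\bar p(\sigma(Y)\mid X,Y,Z)}.$$
Since $\sigma$ satisfies every edge, $0\le\gamma\le g$. By Jensen's inequality,
$$\mathbb E\log\frac1{q(\sigma(Y)\mid Y,Z)}\le\gamma. \tag{3.4}$$

**Constructing the list.** The list $\mathcal L_0$ has two proxies. The *empty* proxy has $Z=\emptyset$ and uniform guesses. The *exact* proxy has $Z=X$ and guesses the label that $\zeta$ gives to $X$. To obtain $\mathcal L_{d+1}$, add to $\mathcal L_d$ the following two proxies for each of its members.

*Pin.* Use the joint law of the tuple $(Z,X')$ and the variable $X$. When $x'$ is labeled $\alpha'$, guess according to
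$$p_1(\alpha\mid x,(z,x'))=\mathbb E\left[\frac{p(\alpha\mid x,z)\,\mathbf 1\{\pi_{xY}(\alpha)=\pi_{x'Y}(\alpha')\}}{\bar p(\pi_{x'Y}(\alpha')\mid x,Y,z)}\ \middle|\ X=x,X'=x',Z=z\right],$$
with the convention $0/0=0$.

*Step.* Use the joint law of the tuple $Z$ and the variable $X'$. Guess according to
$$p_2(\alpha\mid x',z)=\mathbb E\left[\frac{q(\pi_{x'Y}(\alpha)\mid Y,z)}{|\pi_{x'Y}^{-1}(\pi_{x'Y}(\alpha))|}\ \middle|\ X'=x',Z=z\right].$$

Both tables sum to at most 1 over $\alpha$. At the true labels, the indicator in $p_1$ equals 1. So Jensen's inequality and (3.4) give
$$g_1\le g-\gamma,\qquad g_2\le\gamma+\ell,\qquad\text{where}\quad\ell=\mathbb E\log|\pi_{XY}^{-1}(\sigma(Y))|. \tag{3.5}$$
In particular, $g$ is finite for every proxy in the list.

The list $\mathcal L_M$ has at most $2\cdot3^M$ members, with tuples of length at most $M+1$. All tables can be computed exactly in time $N^{O(M)}$, without knowing $\sigma$.

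**Testing the list.** Each proxy gives two tests. In both, a right variable $y$ uses the distribution $\nu_y(z)=\Pr[Z=z\mid Y=y]$. A left variable $x$ uses $\mu_x(z)=\Pr[Z=z\mid X=x]$ in the first test, and $\mu_x(z)=\Pr[Z=z\mid X'=x]$ in the second.

Every variable selects a tuple from its distribution by Fact 3.6, with the same exponentials for all variables. (Sampling the exponentials to polynomially many bits changes the probabilities negligibly.) This partitions the variables into groups, one for each tuple $z$.

In the group of $z$, try every labeling $\zeta$ of $z$. The right variables draw labels from $q(\cdot\mid y,z,\zeta)$, completed arbitrarily to a distribution. Each left variable then takes the label that satisfies the most edges within the group. Keep the best outcome for each group.

The algorithm returns the best assignment over all tests. Let $2^{-L}$ be the largest expected value of a single test, so that the output has expected value at least $2^{-L}$.

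**Analyzing a test.** In each group, the outcome is at least as good as the one obtained from $\zeta=\sigma(z)$ with the left variables labeled by $\sigma$. By Fact 3.6, the expected value of a test is therefore at least
$$\mathbb E_{(x,y)}\sum_z\frac{\mu_x(z)\nu_y(z)}{\mu_x(z)+\nu_y(z)}\ q(\sigma(y)\mid y,z),$$
where $(x,y)$ is a uniformly random edge. This equals $\mathbb E\big[q(\sigma(Y)\mid Y,Z)/(1+r)\big]$, where
$$r=\frac{\mu_X(Z)}{\nu_Y(Z)}\ \text{ in the first test},\qquad r=\frac{\nu_Y(Z)}{\mu_{X'}(Z)}\ \text{ in the second}.$$

In both cases $\mathbb E[1/r]\le1$, so
$$\mathbb E\log(1+r)=\mathbb E\log r+\mathbb E\log(1+1/r)\le\mathbb E\log r+1.$$
The quantity $\mathbb E\log r$ equals $I(Z;X\mid Y)$ in the first test and $I(Z;Y\mid X')$ in the second. By (2.1), these two numbers add up to $I(Z;X)-I(Z;X')=I(Z;X\mid X')$.

Applying Jensen's inequality and (3.4) to the test with the smaller of the two numbers, we conclude that every proxy in $\mathcal L_M$ satisfies
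$$L\le\gamma+\tfrac12I(Z;X\mid X')+1. \tag{3.6}$$
The empty proxy has $\gamma=\log k-\ell$, and the exact proxy has $\gamma=0$. For these two, (3.6) says
$$\log k-\ell\ge L-1,\qquad H(X\mid X')\ge2L-2. \tag{3.7}$$

**Applying Lemma 3.1.** Put $\kappa=\log k$, $s=\frac12I(X;X')$, and $\eta=1$. To each proxy associate
$$J=\tfrac12I(Z;X),\qquad\Delta=\kappa-g,\qquad c=\tfrac12I(Z;X\mid X'),\qquad\delta=L-\gamma.$$
Let $\mathcal S_d$ be the set of points $(J,\Delta)$ of proxies in $\mathcal L_d$. The empty proxy gives $(0,0)$. The three conditions hold as follows.

- (Test) is inequality (3.6).
- (Pin): by (2.1), $J_1=s+c$. By (3.5), $\Delta_1\ge\Delta+\gamma=\Delta+L-\delta$.
- (Step): by (2.1), $J_2=J-c$. By (3.5) and (3.7), $\Delta_2\ge\log k-\ell-\gamma\ge\delta-1$.

The second bound of Lemma 3.1 and (3.7) now give
$$\log N\ge H(X)+\kappa=H(X\mid X')+(\kappa+2s)\ge2L+\tfrac{28}9L-O\Big(1+\frac{\log N}M\Big).$$
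Hence $L\le\frac9{46}\log N+O(1+\frac{\log N}M)$, as required. $\square$

*Proof of Fact 3.6.* Put $m(z')=\max\{\mu(z')/\mu(z),\ \nu(z')/\nu(z)\}$. Apart from ties, which have probability zero, both distributions select $z$ exactly when $E_{z'}>m(z')E_z$ for all $z'\ne z$. This event has probability
$$\int_0^\infty e^{-t}\prod_{z'\ne z}e^{-m(z')t}\,dt=\frac1{\sum_{z'}m(z')}\ \ge\ \frac1{1/\mu(z)+1/\nu(z)}.\qquad\square$$

## A Proofs of the Corollaries

*Proof of Corollary 1.3.* A game is a Max 2-CSP instance whose edges are weighted by the probabilities of the question pairs. Discard the edges that have no allowed pair, and let $\omega$ be the largest remaining weight. The optimum is at least $\omega$. So discarding the edges of weight below $\omega/n^2$ loses at most half of the optimum.

The remaining edges fall into $O(\log n)$ groups, within each of which the weights differ by a factor of at most 2. Apply Theorem 1.1, with $\varepsilon/2$, to each group and return the best assignment. $\square$

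*Proof of Corollary 1.4.* Apply Theorem 1.2 with $\varepsilon/2$. For large $N$, on a satisfiable instance the expected value of the output is at least $2N^{-9/46-\varepsilon}$. Values lie in $[0,1]$, so one run exceeds $N^{-9/46-\varepsilon}$ with probability at least $N^{-9/46-\varepsilon}$.

Polynomially many runs therefore find such an assignment with high probability, whereas none exists in the other case. Instances with bounded $N$ are solved by exhaustive search. The distinguishing problem thus has a polynomial-time algorithm with one-sided error, and its NP-hardness would imply $\mathrm{NP}=\mathrm{RP}$. $\square$
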